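\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\Qb}{\bar{\mathbb Q}}\newcommand{\LL}{\mathbb L}
\newcommand{\EE}{\mathbb E}\newcommand{\Hp}{\mathcal H_p}\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\erf}{erf}\DeclareMathOperator{\Nm}{N}

\begin{document}
\title[RM values of real quadratic Borcherds products]{Algebraicity of the RM values of real quadratic Borcherds products}
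\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Darmon and Vonk conjectured that rigid meromorphic cocycles take algebraic values at real multiplication points. We prove this for real quadratic Borcherds products, for every odd prime $p$ and at every RM point, inert or ramified. The proof shows that a generating series of logarithms of RM values is a cusp form of weight $3/2$, up to logarithms of algebraic numbers. We also obtain a Shimura reciprocity law, and we show that every ring class field of a real quadratic field, with $\sqrt{-d}$ adjoined, is generated by a power of one such value.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $-d<0$ be a fundamental discriminant and let $\chi$ be its genus character on binary quadratic forms. Weighting CM points by $\chi$ gives twisted Heegner divisors on a modular curve. Their heights against a fixed divisor are the coefficients of a cusp form of weight $3/2$, and a linear relation among the coefficients of all such cusp forms is realised by a Borcherds product (\cite{GKZ}, \cite{Bo}, \cite{BO}). The CM values of that product are algebraic, because the curve and its CM points are defined over number fields.

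Now let $p\nmid d$ be an odd prime, and put $\eta=\big(\frac{-d}{p}\big)$ and $\Gamma=\SL_2(\Z[1/p])$. For a positive integer $D\equiv0,3\pmod 4$ with $dD$ not a square, and for $r,s\in\mathbb P_1(\Q)$, consider the finite product
\begin{equation}\label{RD}
R_D\{r,s\}(z)=\prod_{\mathrm{disc}(Q)=dD}Q(z,1)^{\chi(Q)\,\gamma_Q\cdot(r,s)}.
\end{equation}
Here $Q$ runs over integral forms, and $\gamma_Q\cdot(r,s)$ is the intersection number of the geodesic of $Q$ with the path from $r$ to $s$. Call $D$ \emph{admissible} if $dD$ is not a square in $\Q_p$. In that case the limit
\begin{equation}\label{JD}
J_D=\lim_{k\to\infty}R_{Dp^{2k}}^{\,\eta^k}\;R_{Dp^{2k+2}}^{\,\eta^{k+1}}
\end{equation}
is a modular symbol of rigid meromorphic functions on Drinfeld's upper half-plane $\Hp$, and it is $\Gamma$-invariant up to constants. It is a multiplicative relative of the cocycles $J_{k,D}$ from which Negrini \cite{Ne} builds a Shimura--Shintani kernel.

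Let $S^\eta$ be the space of cusp forms of weight $3/2$ in Kohnen's plus space of level $4p$ on which $U_{p^2}$ acts by $\eta$. A \emph{relation} is a finitely supported family of integers $c(D)$, indexed by the admissible $D$, such that $\sum c(D)a_D(g)=0$ for all $g\in S^\eta$. Its \emph{real quadratic Borcherds product} is
$$\Psi_c=\prod_D J_D^{\,c(D)}.$$
Any $1+\dim S^\eta$ admissible integers support a non-zero relation. Relations also arise, by the residue theorem, from principal parts of weakly holomorphic forms of weight $1/2$, and Darmon and Vonk \cite{DV2} lift such forms to rigid meromorphic cocycles. Lemma \ref{compare} shows that for our purposes the values of a cocycle depend only on its divisor, so the choice of construction does not matter.

The conjecture of \cite{DV1}, extended to orthogonal groups in \cite{DGL}, predicts that the value $\Psi_c[\tau]$ at a real multiplication (RM) point $\tau\in\Hp$ is algebraic. No algebraic variety is available to explain this. The goal of this paper is to prove it.

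\subsection*{Statement of results and outline}
Let $\tau$ be an RM point of discriminant $D_\tau$ and put $K=\Q(\tau)$. Moving $\tau$ by $\GL_2^+(\Z[1/p])$ changes the values at most by inversion, so we assume $p^2\nmid D_\tau$. Let $H_\tau$ be the ring class field of discriminant $D_\tau$, in the wide sense. Let $H$ be the largest subfield of $H_\tau(\sqrt{-d})$ in which the prime of $K$ above $p$ splits completely. If $p$ is inert, then $H=H_\tau(\sqrt{-d})$. We write $\doteq$ for equality up to roots of unity and rational powers of the fundamental unit of $K$.

\begin{thmA}
There are elements $\alpha_D\in H^\times\otimes\Q$ and a cusp form $\Phi_\tau\in S^\eta$, with coefficients in $\C_p$, such that for every admissible $D$
$$\ord_pJ_D[\tau]=\ord_p\alpha_D,\qquad \log_pJ_D[\tau]=\log_p\alpha_D+a_D(\Phi_\tau).$$
\end{thmA}

Applying a relation removes the cusp form, and we obtain our main theorem.

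\begin{thmB}
Let $c$ be a relation, and let $\Psi$ be $\Psi_c$ or any rigid meromorphic cocycle whose divisor is a rational multiple of that of $\Psi_c$.
\begin{enumerate}
\item The value $\Psi[\tau]$ is algebraic, and a power of it lies in $H$.
\item Let $\mathfrak b$ be an ideal prime to $pdD_\tau$, with Artin symbol $\sigma_{\mathfrak b}$, and let $\Z\tau_{\mathfrak b}+\Z$ be homothetic to $\mathfrak b^{-1}(\Z\tau+\Z)$. Then $\sigma_{\mathfrak b}(\Psi[\tau])\doteq\Psi[\tau_{\mathfrak b}]^{\left(\frac{-d}{\Nm\mathfrak b}\right)}$.
\item Every rational prime $r\ne p$ below the divisor of $\Psi[\tau]$ is non-split in $K$. It divides either $2dD_\tau$ or a positive integer $(dDD_\tau-x^2)/p$ with $c(D)\ne0$.
\end{enumerate}
\end{thmB}

\begin{thmC}
If $p$ is inert in $K$, there is a relation $c$ such that $K(\Psi_c[\tau]^N)=H_\tau(\sqrt{-d})$ for all sufficiently divisible $N\geq1$.
\end{thmC}

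This is not the whole conjecture of \cite{DV1}. We do not treat $p=2$, or cocycles whose divisors do not come from relations.

The closest earlier result is that of Darmon, Pozzi and Vonk \cite{DPV} on the Dedekind--Rademacher cocycle, which has no zeros or poles. We follow their plan of taking the ordinary projection of a first order deformation of a weight one form. Daas \cite{Da} used this plan at CM points, and Darmon and Vonk have described in lectures a related approach to $p$-adic heights of RM divisors. Deformations of real dihedral forms are studied in \cite{BD} and \cite{DLR}. The passage from weight one to weight $3/2$ imitates the CM theory of \cite{BY} and \cite{Eh}. In other recent work, Sprehe \cite{Sp} proved the antisymmetry of real quadratic singular moduli, and Radchenko and Wheeler \cite{RW} proved the algebraicity of archimedean Stark--Shintani invariants.

Differentiating a Hida family only gives the norm of $J_D[\tau]$ to $\Q_p$. The other half would come from deforming a character of $K$ by $\log_p(\lambda/\bar\lambda)$, but the fundamental unit forbids such a deformation. Our substitute is the mock modular form of Charollois and Li \cite{CL}, with its logarithms read $p$-adically. We correct it to an overconvergent form, in the spirit of \cite{GKO}. The main new step is to identify the correction. We do so modulo $p^k$, where an auxiliary prime of Taylor--Wiles type cancels the unit.

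Section \ref{products} constructs $J_D$, and Section \ref{cones} relates it to mock theta functions. Section \ref{weightone} contains the result in weight one. The three theorems are proved in Section \ref{main}.

\subsection*{Some notation}
We fix embeddings of $\Qb$ into $\C$ and $\C_p$, and normalise $\log_pp=0$. Uniformisers correspond to arithmetic Frobenius elements. We write $\mathcal A^\times\subset\mathcal M^\times$ for the invertible analytic and the non-zero meromorphic functions on $\Hp$, and $v_0$ for the standard vertex of the Bruhat--Tits tree. Modular forms have variable $w$, with $q=e^{2\pi iw}$ and $v=\mathrm{Im}(w)$. Overconvergent forms are allowed poles at the cusps. A high power of $U_p$, or of $U_{p^2}$ in half-integral weight, removes these poles.

Let $V$ be the space of rational binary quadratic forms, with quadratic form $\nu(Q)=\mathrm{disc}(Q)/4d$ and bilinear form $B$. A point of $\mathcal H\cup\mathbb P_1(\Q)$ is identified with a positive semidefinite form vanishing at it. We fix orientations by $\gamma_Q\cdot(z,z')=\frac12(\sgn B(z',Q)-\sgn B(z,Q))$.

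Suppose $Q$ is integral of discriminant $dD$ with $D\equiv0,3\pmod4$. Then $\chi(Q)=\big(\frac{-d}{n}\big)$ if $Q$ represents an integer $n$ prime to $d$, and $\chi(Q)=0$ if there is no such $n$. Extending by zero gives a Schwartz function $\phi$ on $V(\A_f)$. Its parts with $D$ even and $D$ odd span a two-dimensional subrepresentation of the Weil representation of $\mathrm{Mp}_2(\Z)$. Modular forms for this subrepresentation correspond to the plus space under $q\mapsto q^4$ \cite[\S3]{AE}.

\section{The products $J_D$ and their RM values}\label{products}

An $\SL_2(\Z)$-invariant modular symbol with values in a trivial module is zero, since its value at $\{0,\infty\}$ is killed by both $2$ and $3$. Hence the exponents in \eqref{RD} add up to zero, and so $R_D\{\gamma r,\gamma s\}(\gamma z)=R_D\{r,s\}(z)$ for all $\gamma\in\GL_2(\Z)$.

\begin{lemma}\label{conv}
For admissible $D$, the limit \eqref{JD} converges on affinoids to an $\SL_2(\Z)$-invariant modular symbol with values in $\mathcal M^\times$. Its image in $\mathcal M^\times/\C_p^\times$ is $\Gamma$-invariant.
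\end{lemma}
\begin{proof}
We may assume $p^2\nmid D$. For a vertex $x=gv_0$ with $g\in\GL_2^+(\Z[1/p])$, put
$$R_{D,x}\{r,s\}(z)=R_D\{g^{-1}r,g^{-1}s\}(g^{-1}z)^{\eta^{\ord_p\det g}}.$$
This is the product \eqref{RD} taken over the lattice $\Lambda_x=g\cdot V(\Z)$, with $\chi$ extended by $\chi(pQ)=\eta\chi(Q)$.

A form of discriminant $dD$ over $\Z[1/p]$ lies in $\Lambda_x$ for one vertex $x$ if $p\nmid D$, and for two adjacent vertices if $p\mid D$. It lies in $p^{-k}\Lambda_{v_0}$ exactly when one of these vertices is within distance $k$ of $v_0$. So \eqref{JD} is $\prod_xR_{D,x}^2$ if $p\nmid D$ and $\prod_xR_{D,x}$ if $p\mid D$, with the vertices grouped by their distance from $v_0$.

Consider the affinoid of points reducing within distance $h$ of $v_0$, and let $x$ have distance $k>h+1$. Then $g^{-1}$ maps the affinoid into a disc of radius $p^{h-k}$ about a point of $\mathbb P_1(\Q_p)$. The zeros and poles of $R_D$ are at distance at least $p^{-1/2}$ from that point. Hence $R_{D,x}$ is constant on the affinoid modulo $1+p^{k-h-1}\mathcal O_{\C_p}$.

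The product of these constants over all $x$ at distance $k$ is an $\SL_2(\Z)$-invariant symbol with values in a trivial module, so it is trivial. This proves convergence. Modulo constants the order of the factors is irrelevant, which gives the $\Gamma$-invariance.
\end{proof}

Grouping the vertices by their distance from another vertex $x$ gives a lift $J_{D,x}$ of the same class. It is invariant under the stabiliser of $x$ in $\Gamma$. Let $\varepsilon>1$ be the fundamental norm one unit of discriminant $D_\tau$, and let $\gamma_\tau\in\SL_2(\Z)$ act on the column vector $(\tau,1)$ by $\varepsilon$.

\begin{definition}
The value $J_D[\tau]\in K_p^\times\otimes\Q$ is the geometric mean of the numbers $J_{D,x}\{\infty,\gamma_\tau\infty\}(\tau)$, where $x$ runs over the one or two vertices nearest to the reduction of $\tau$.
\end{definition}

Forms vanishing at $\tau$ occur with exponent zero, so this is always defined. Up to $\doteq$, it depends only on the homothety class of $\Z\tau+\Z$. For $J\in H^1(\Gamma,\mathcal M^\times)$ one puts $J[\tau]=J(\gamma_\tau)(\tau)$, as in \cite{DV1}. The divisor of $J$ is its image in $H^1(\Gamma,\mathcal M^\times/\mathcal A^\times)$.

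\begin{lemma}\label{compare}
If $J\in H^1(\Gamma,\mathcal M^\times)$ has the same divisor as $\Psi_c$, then $J[\tau]\doteq\Psi_c[\tau]$.
\end{lemma}
\begin{proof}
Let $\mathcal T_0$ be the set of vertices, and $\mathcal T_1$ the set of edges oriented from even to odd. For $f\in\mathcal M^\times$ and $e\in\mathcal T_1$, let $\partial_ef$ be the difference of the Gauss valuations of $f$ at the two ends of $e$. The class $\partial J\in H^1(\Gamma,\Q^{\mathcal T_1})$ vanishes, because it comes from $H^1(\Gamma,\Q^{\mathcal T_0})=H^1(\SL_2(\Z),\Q)^2=0$.

We also have $\partial J_D=0$. Indeed $\partial_eR_{D,x}=0$ unless $p\mid D$ and $x$ is an end of $e$. In that case the two ends contribute, with opposite signs, the total exponent of the forms common to both lattices.

So $J/\Psi_c$ comes from the kernel of $\partial$ on $H^1(\Gamma,\mathcal A^\times/\C_p^\times)$. Van der Put's exact sequence
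$$0\to\mathcal A^\times/\C_p^\times\to\Z^{\mathcal T_1}\to\Z^{\mathcal T_0}\to0$$
shows that this kernel has rank one. It contains the automorphy factor $cz+d$, whose value at $\tau$ is $\varepsilon^{\pm1}$. Hence a power of $J/\Psi_c$ is a power of the automorphy factor, modulo constants. On the stabiliser of a vertex these constants form a character of order dividing $12$.
\end{proof}

\section{Sums over cones and mock theta functions}\label{cones}

Consider a rational quadratic space of signature $(n,1)$, with quadratic form $\nu$ and bilinear form $B$. Let $\varphi$ be a Schwartz function on its finite adelic points. For negative vectors $z,z'$ in the same component, put
\begin{align*}
C_{z,z'}(\varphi)&=\tfrac12\sum_x\varphi(x)\big(\sgn B(z',x)-\sgn B(z,x)\big)q^{\nu(x)},\\
E_z(\varphi)&=\tfrac12\sum_x\varphi(x)\Big(\erf\big(B(z,x)\sqrt{\pi v/|\nu(z)|}\big)-\sgn B(z,x)\Big)q^{\nu(x)}.
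\end{align*}
The series $C_{z,z'}(\varphi)$ has only positive exponents. Each of its coefficients is a finite sum, so it makes sense for any function $\varphi$.

By an \emph{equivariant family} we mean a linear map from a finite-dimensional subrepresentation of the Weil representation to forms of weight $(n+1)/2$, which intertwines the Weil action with the slash action. Zwegers \cite[Ch.~2]{Zw} proved that
$$\widehat C_{z,z'}=C_{z,z'}+E_{z'}-E_z$$
is an equivariant family.

\begin{lemma}\label{mock}
Let $z$ be rational. There are Laurent series $M_z(\varphi)$, in a fractional power of $q$, such that $M_z+E_z$ is an equivariant family. If $\varphi$ is integer valued, then $192M_z(\varphi)$ has integer coefficients.
\end{lemma}
\begin{proof}
Choose a small lattice that splits along $z^\perp\oplus\Q z$. Then $E_z(\varphi)$ is a sum of products of theta series of $z^\perp$ with unary series. The unary series are the non-holomorphic parts attached to the shadows $\pm\frac1{2\sqrt N}\sum_{j\equiv h\,(2N)}jq^{j^2/4N}$. By \cite[Theorem 1.1]{LS}, twice this vector of shadows belongs to a vector-valued mock modular form with coefficients in $\frac1{96}\Z$, for every $N$.
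\end{proof}

It will be important that the denominator does not depend on the level. The lemma implies that, modulo weakly holomorphic forms,
\begin{equation}\label{cobound}
C_{z,z'}(\varphi)\equiv M_{z'}(\varphi)-M_z(\varphi).
\end{equation}

\subsection{The ternary space}
For $z\in\mathcal H$ and $dD$ not a square, put $n_D(z)=\sum_Q\chi(Q)\,\gamma_Q\cdot(\infty,z)$, summed over the integral forms of discriminant $dD$.

\begin{lemma}\label{cusp}
Let $z$ be a CM point. The $n_D(z)$ extend to a series $N_z=\sum_{D\ge0}n_D(z)q^{D/4}$ with rational coefficients, such that $N_z-M_z(\phi)$ becomes a weakly holomorphic form in the plus space of level $4$ under $q\mapsto q^4$.
\end{lemma}
\begin{proof}
The derivatives $\partial_y\widehat C_{iy,z}(\phi)$ and $\partial_{\bar w}E_{iy}(\phi)$ are sums of $\phi(Q)$ times a linear form times a Gaussian. The terms $Q=[a,b,c]$ with $a\ne0$ contribute $O(e^{-Cy^2})$ as $y\to\infty$. So do the terms with $a=0$, by Poisson summation in $c$, because $\sum_{c\bmod d}\phi([0,b,c])=0$.

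Hence $\widehat C_{iy,z}(\phi)$ has a modular limit, and the limit minus $E_z(\phi)$ is holomorphic. Call this difference $N_z$. If $dD$ is not a square, the coefficient of $q^{D/4}$ in $E_{iy}(\phi)$ tends to zero, so that of $N_z$ is $n_D(z)$. It vanishes for $D<0$.

An automorphism of $\C$ therefore changes $N_z-M_z(\phi)$ by a holomorphic form of weight $3/2$ in the plus space of level $4$. That space is zero, so $N_z$ is rational.
\end{proof}

Let $Q_\tau=[a_\tau,b_\tau,c_\tau]$ be a primitive form vanishing at $\tau$. The coordinates $\lambda=Q(\tau,1)$ and $x=bb_\tau-2ac_\tau-2ca_\tau$ identify $V$ with $K\oplus\Q$, and
\begin{equation}\label{split}
\nu=\delta\Nm\lambda+\frac{x^2}{4dD_\tau},\qquad \delta=-\frac{a_\tau^2}{dD_\tau}.
\end{equation}
The matrix $\gamma_\tau$ fixes $x$ and multiplies $\lambda$ by $u=\varepsilon^{-2}$. Take a CM point $z$ on the geodesic of $\tau$, so that $z$ lies in the plane $K$. Cut the path from $\infty$ to $\gamma_\tau\infty$ at $z$ and at $uz$. The first and last pieces cancel up to a power of $u$, so in $K^\times\otimes\Q$ the number $R_D\{\infty,\gamma_\tau\infty\}(\tau)$ equals
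\begin{equation}\label{Rtau}
R_D[\tau]:=u^{-n_D(z)}\prod_{\mathrm{disc}(Q)=dD}\lambda^{\chi(Q)\,\gamma_Q\cdot(z,uz)}.
\end{equation}
There is one exception. If a multiple of $Q_\tau$ has discriminant $dD$, the two numbers may differ by a power of $\varepsilon$. Its exponent is multiplied by $\eta$ when $D$ is replaced by $Dp^2$. So in all cases we may use \eqref{Rtau} to compute $J_D[\tau]$ up to $\doteq$.

Finally, $\gamma\mapsto C_{z,\gamma z}(\phi)$ is a homomorphism on $\SL_2(\Z)$, and therefore
\begin{equation}\label{degzero}
C_{z,uz}(\phi)=0.
\end{equation}

\subsection{The binary space}
Now take $K$ with the form $\delta\Nm$, for any $\delta\in\Q^\times$, and a negative vector $z\in K$ with $z>0$. Let $u_0>1$ generate the totally positive units, and let $u=u_0^m\neq1$ fix $\varphi$. For $n\in\Q^\times$ put
$$a_\varphi(n)=\frac1{|m|}\sum_{\lambda\in K^\times/u^\Z,\ \delta\Nm\lambda=n}\sgn(\lambda)\varphi(\lambda).$$
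Hecke's theta series of weight one is $\theta(\varphi)=\sum_{n>0}a_\varphi(n)q^n=\frac1mC_{z,uz}(\varphi)$. Let $K^1$ be the group of norm one elements. For $\Qb$-valued $\varphi$ define a series with coefficients in $\Qb\otimes K^1$ by
$$Z(\varphi)=\tfrac1m\Big(C_{z,uz}\big(\varphi\otimes\lambda/\bar\lambda\big)-M_z(\varphi)\otimes u^2\Big).$$
The next lemma is due to Charollois and Li \cite{CL}. We include a proof in our normalisation.

\begin{lemma}\label{harmonic}
The functions $\widehat Z(\varphi)=\log|Z(\varphi)|-\sum_{n<0}a_\varphi(n)\Gamma(0,4\pi|n|v)q^n$ form an equivariant family. Here $\log|\cdot|$ is applied to the factor $K^1$.
\end{lemma}
\begin{proof}
Put $z_s=(e^sz,e^{-s}\bar z)$. Integrate the equivariant family
$$-\tfrac2m\big(M_z+E_z+\widehat C_{z,z_s}\big)=-\tfrac2m\big(M_z+C_{z,z_s}+E_{z_s}\big)$$
from $s=0$ to $s=\log u$. A positive vector $\lambda$ enters the cone when $2s=\log|\lambda/\bar\lambda|-\log|z/\bar z|$. So the first two terms give $\log|Z(\varphi)|$ plus a constant multiple of $\theta(\varphi)$.

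The third term unfolds to a sum of integrals over $\mathbb R$. For positive $\lambda$ the integrand is odd about the point of entry. For negative $\lambda$ we use $\int_{\mathbb R}(1-\erf(a\cosh s))\,ds=\Gamma(0,a^2)$.
\end{proof}

\section{A $p$-adic completion of the mock modular form}\label{weightone}

Let $\psi$ be a totally odd character of $\Gal(H/K)$. As an idele class character it is trivial on $\A^\times$ and on $K_p^\times$. Let $S$ be the set of primes other than $p$ dividing $2dD_\tau$.

To keep track of rationality we use the coefficient ring $R=\Qb\otimes_\Q\Qb_p$. Characters and Schwartz functions take values in the first factor, and $p$-adic logarithms in the second. The ring $R$ is a union of finite products of copies of $\Qb_p$, and all $p$-adic arguments are made one copy at a time.

The units of $H$ have no totally odd part. By class field theory there is thus a unique continuous homomorphism
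$$\kappa:\A_H^\times/H^\times\to R,\qquad \kappa(\sigma x)=\psi(\sigma)^{-1}\kappa(x),$$
whose component $\kappa_p:K_p^\times\to R$ at the chosen place is $\log_p$ on units.

For $r\neq p$, let $\LL_r\subset R$ be the $\Qb$-span of the values of $\kappa$ at uniformisers above $r$. Such a value is a rational multiple of $\sum_\sigma\psi(\sigma)\otimes\log_p(\sigma\beta)$, where $\beta$ generates a power of the prime. By unique factorisation the sum of the $\LL_r$ is direct, and $\LL_r\ne0$ if $r\notin S$ is inert in $K$.

For a Schwartz function $\varphi$ on $\A_{K,f}$, let $\varphi^\psi(\lambda)$ be the average of $\psi(t)\varphi(\lambda t/\bar t)$. Here $t$ runs over fixed representatives, trivial at $S$ and $p$, of a sufficiently fine finite quotient of $\A_{K,f}^\times/K^\times\A_f^\times$. Finally put $\EE=\log_p(E_{2p-2})/(2p-2)$, where $E_{2p-2}\equiv1\pmod p$ is the Eisenstein series of level one.

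\begin{theorem}\label{wt1}
Fix $\delta\in\Q^\times$. Let $\varphi=\varphi_S\otimes\varphi^S$, where $\varphi_S$ runs over a finite-dimensional $\SL_2(\Z_S)$-stable space of $\Qb$-valued functions. Assume that $\varphi_p$ is the characteristic function of $\{\delta\Nm\lambda\in\Z_p\}$, and that the other components of $\varphi^S$ are characteristic functions of self-dual lattices. Then there is a series $A(\varphi)=\sum_{n>0}A_n(\varphi)q^n$ such that, for
$$F(\varphi)=\tfrac1m\Big(C_{z,uz}(\varphi^\psi\kappa_p)-\log_p(u)M_z(\varphi^\psi)\Big)+A(\varphi),$$
the series $F(\varphi)-\EE\,\theta(\varphi^\psi)$ form a $\Gamma_0(p)$-equivariant family of overconvergent forms of weight one. Moreover:
\begin{enumerate}
\item[(a)] $A_n(\varphi)=0$ unless $n\in\Z_p$ and $n/\delta$ is not a norm from $K_p$.
\item[(b)] If $\varphi'_S(\lambda)=\varphi_S(\lambda/p)$ and $n\in\Z_p$, then $A_{p^2n}(\varphi')=A_n(\varphi)$.
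\item[(c)] $A_n(\varphi)$ lies in the sum of the $\LL_r$ over the non-split $r\neq p$ with $r\in S$ or $\ord_rn>0$.
\end{enumerate}
\end{theorem}

The proof takes up the rest of this section.

\subsection{The dihedral representation}
Choose a finite order Hecke character $\xi$ of $K$ with $\xi(t/\bar t)=\psi(t)$. After twisting by a Dirichlet character we may assume that $\xi$ is unramified outside $S$, that $\xi_\infty$ is the sign at the chosen real place, and that $\xi_p=\mu\circ\Nm$ with $\mu$ unramified. Put $\alpha=\mu(p)$. Let $\rho=\mathrm{Ind}_K^\Q\xi$, and let $\pi$ be the corresponding cuspidal representation of weight one.

An adelic form $f$ is a collection of classical forms $f_y$, its restrictions to $\mathcal H\times\mathrm{diag}(y,1)$ for $y\in\hat\Z^\times$. We call $f_1$ the identity component. For $n>0$ the $n$-th coefficient of $f_y$ is $W_f(ny)$, for a function $W_f$ on $\A_f^\times$. We normalise the group action so that $\mathrm{diag}(x,1)$ translates $W_f$.

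The $W_f$ with $f\in\pi$ holomorphic make up the Kirillov model. By the construction of $\pi$ in \cite{JL}, this model is spanned by the functions
$$W_\varphi(y)=\int_{\delta\Nm x=y}\varphi(x)\xi(x)\,dx,\qquad\delta\in\A_f^\times,$$
and $\varphi\mapsto W_\varphi$ is $\SL_2(\A_f)$-equivariant. If $\delta\notin\Q^\times\Nm\A_{K,f}^\times$, then $W_\varphi$ vanishes on $\Q^\times$. If $\delta\in\Q^\times$, Hasse's norm theorem and unfolding give, for a suitable Haar measure,
\begin{equation}\label{unfold}
W_\varphi(n)=a_{\varphi^\psi}(n)\qquad\text{for $n\in\Q^\times$ of either sign.}
\end{equation}

From now on adelic forms are unramified outside $S\cup\{p\}$, have level $\Gamma_1(p)$ at $p$, and have the central character of $\pi$. Let $W^S$ be the product of $W_p=\mu\cdot1_{\Z_p}$ and the normalised spherical functions at the other primes outside $S$. We identify the representation $\pi_S$ of $G_S=\GL_2(\Q_S)$, over $\Qb$, with the forms for which $W_f=W_SW^S$.

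For $\varphi$ as in the theorem, $W_{\varphi,p}$ is a multiple of the restriction of $W_p$ to $\delta\Nm K_p^\times$. On $\Q^\times$ this restriction is already imposed by the other places, through the product formula. So \eqref{unfold} also holds for $W_SW^S$, where $W_S$ is a fixed multiple of $W_{\varphi,S}$.

\subsection{Galois deformations}
The ordinary Hecke algebra of any tame level carries a pseudo-character $T$ of $G_\Q$, with determinant $\Delta$. It satisfies two local identities, because they hold on classical forms (\cite{Ca}, \cite{Wi}). For $r\neq p$ dividing the level, $g$ a Frobenius lift at $r$, and $j$ at least the exponent of $r$ in the level,
\begin{equation}\label{atr}
U_r^j\big(U_r^2-T(g)U_r+\Delta(g)\big)=0.
\end{equation}
For $x\in G_\Q$ and $g,h\in G_{\Q_p}$, with $\Upsilon$ the unramified character taking Frobenius to $U_p$,
\begin{equation}\label{atp}
T\big(x\,(g-\Delta\Upsilon^{-1}(g))\,(h-\Upsilon(h))\big)=0.
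\end{equation}

Fix $g_0\in G_{\Q_p}\setminus G_K$. Choose a basis in which $\rho|_{G_K}=\mathrm{diag}(\xi,\xi')$, with $\xi'$ the conjugate of $\xi$, and $\rho(g_0)=\mu(g_0)\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Let $X^2=0$. Since $\rho$ is irreducible, every first order deformation of $\tr\rho$ with fixed determinant is the trace of $\tilde\rho=(1+Xc)\rho$, for a cocycle $c=(c_{ij})$ of trace zero \cite{Ny}.

\begin{lemma}\label{galois}
\emph{(i)} Over $\Qb_p$ we may take $c_{11}=0$. Then $\tr(c\rho)(g)$ is zero for $g\in G_K$, and is a root of unity times $c_{21}(g^2)$ otherwise. The restriction of $c_{21}$ to $G_H$ is a character with the same equivariance as $\kappa$.

\emph{(ii)} If $\tilde\rho$ satisfies \eqref{atp} with $\Upsilon=\mu(1+X\omega)$, then $c_{11}+c_{21}=\omega$ on $G_{K_p}$. Modulo $p^k$ the same holds up to a power of $p$ independent of $k$.
\end{lemma}
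\begin{proof}
The only $\Z_p$-extension of $K$ is cyclotomic, so the class of $c_{11}$ is zero. The rest of (i) follows from $c(g^2)=c(g)+\rho(g)c(g)\rho(g)^{-1}$ and $\xi'/\xi=\psi^{-1}$.

For (ii), take $g=g_0$ and $h\in G_{K_p}$. Then \eqref{atp} says that $\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)(c(h)-\omega(h))$ is orthogonal to every $\rho(x)$ under the trace form. The $\rho(x)$ span a lattice in the matrix algebra.
\end{proof}

Let $M^\dagger$ be the space of overconvergent adelic forms of weight one over $R$. Let $P$ be the projector onto the generalised eigenspace where $U_p$ and the $T_r$, for $r\notin S$, have the eigenvalues of $W^S$. The following is a variant of \cite{BD}.

\begin{lemma}\label{etale}
We have $PM^\dagger=\pi_S\otimes R$.
\end{lemma}
\begin{proof}
A tangent vector to the Hecke algebra of $PM^\dagger$ gives a cocycle $c$. By Lemma \ref{galois}, the character $c_{21}$ is unramified at $p$, hence zero, and then $\omega=0$. So $U_p$ and the $T_r$ act by scalars.

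A form in $PM^\dagger$ is therefore determined by a function on $\Q_S^\times$, so $PM^\dagger$ has only one Whittaker functional up to scalars. If its quotient by $\pi_S$ were non-zero, that quotient would have an irreducible subquotient with a one-dimensional component at some $r\in S$. Twist so that this component is unramified. In view of the central character, $U_r^2$ acts on it by $r$ times a root of unity. But by \eqref{atr} the non-zero eigenvalues of $U_r$ are roots of unity.
\end{proof}

\subsection{Two extensions}
We construct two exact sequences of smooth $G_S$-modules
\begin{equation}\label{ext}
0\to\pi_S\otimes R\to\X\to\pi_S\to0,
\end{equation}
with Hecke operators, $q$-expansions and the central character of $\pi_S$.

\emph{The extension $\X^+$.} Overconvergent forms of weight $1+X$ are obtained from those of weight one by multiplying by $1+X\EE$ \cite{Co}. Their generalised eigenspace is free over $R[X]$, and by Lemma \ref{etale} it lifts $\pi_S\otimes R$. We keep the lifts of $\pi_S$ and take the coefficient of $X$ as the $q$-expansion.

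To fix the central character, we twist by $1-\frac X2\log_p\chi_{\rm cyc}$, where $\chi_{\rm cyc}(y)=|y|^{-1}y_p^{-1}$. The twist does not change identity components.

\emph{The extension $\X^-$.} By Baker's theorem, $\log|\cdot|$ embeds $\Qb\otimes K^1$ in $\C$. Consider the $\Qb$-span of all the $\widehat Z(\varphi)$, for all $\delta$, and of the weakly holomorphic forms with coefficients in $\Qb\otimes K^1$. It is stable under $\SL_2(\Z)$ by Lemma \ref{harmonic}, and under upper triangular matrices by inspection. So it is stable under $\GL_2^+(\Q)$.

Let $\mathcal Z$ be the space of adelic forms $f$ with components in this span, whose non-holomorphic parts are
$$-\sum_{n<0}(W_SW^S)(ny)\,\Gamma(0,4\pi|n|v)q^n$$
for some $W_S\in\pi_S$. The lowering operator sends $f$ to a fixed multiple of the antiholomorphic vector of $\pi$ with Kirillov function $W_SW^S$. Hence $f\mapsto W_S$ is equivariant. It is onto, since by \eqref{unfold} we can choose the components one at a time and then average. Its kernel consists of weakly holomorphic forms.

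Applying $\log_p$ to $K^1$ maps this kernel to $M^\dagger$. The push-out of $\mathcal Z$ is an extension of $\pi_S$ by $M^\dagger$, to which $P$ extends. Let $\X^-$ be the image of $P$. By construction, the $q$-expansion of $Pf$ differs by an overconvergent form from $\log_p$ of the holomorphic part of $f$.

\medskip
In both extensions the $q$-expansions have no poles, because $\alpha\ne0$. They have no constant terms, because $\rho$ is irreducible. If $x\in\X$ lies above $W_S$, its coefficient function has the shape
\begin{equation}\label{shape}
W_x=W'_x\,W^S+W_S\,\dot W^S.
\end{equation}
Here $W'_x$ is a function on $\Q_S^\times$, and $W^S+X\dot W^S$ is the product of local functions determined by the deformed Hecke eigenvalues. Its factor at $p$ is $\mu(1+X\omega)1_{\Z_p}$, for a homomorphism $\omega:\Q_p^\times\to R$. On $\Z_p^\times$ we have $\omega^+=\frac12\log_p$ and $\omega^-=0$.

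Lifting the newvector of $\pi_S$ gives a normalised series $\sum\tilde a_nq^n$ over $R[X]$ with multiplicative coefficients. We say that $\X$ is \emph{attached to} the cocycle $c$ if
\begin{equation}\label{rec}
\tilde a_{r^{j+2}}-\tr\tilde\rho(g)\,\tilde a_{r^{j+1}}+\det\tilde\rho(g)\,\tilde a_{r^j}=0\qquad(j\gg0)
\end{equation}
for all $r\ne p$ and all Frobenius lifts $g$ at $r$, and if the same holds after twisting by any Dirichlet character unramified outside $S$.

\begin{proposition}\label{key}
The extensions $\X^\pm$ are attached to cocycles $c^\pm$ with $c^\pm_{11}=0$. For $x\in K_p^\times$ we have
$$c_{21}^+(x)=\omega^+(\Nm x),\qquad c_{21}^-(x)=\omega^-(\Nm x)-\log_p(x/\bar x).$$
\end{proposition}
\begin{proof}
For $\X^+$ this follows from \eqref{atr}, \eqref{atp} and Lemma \ref{galois}. The elements of $\X^-$ are not known to be modular, so they need a separate argument. We work over the ring of integers $\mathcal O$ of a large finite extension of $\Q_p$.

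The newvector is $\theta=\sum\xi(\mathfrak a)q^{\Nm\mathfrak a}$, with $\alpha\sum\xi(\mathfrak a)q^{p\Nm\mathfrak a}$ added if $p$ is inert. Let $Y=\sum b_nq^n$ be its lift, with $b_1=0$. Separating the ideal classes writes $\theta=\sum_i\theta(\varphi_i)$, where each $\varphi_i$ is fixed by $u=u_0$. The same $\varphi_i$ give the Kirillov function at negative $n$. So $Y-\sum_i\log_pZ(\varphi_i)$ is overconvergent.

\emph{Step 1: an auxiliary prime.} Fix $k\ge1$. Since $p$ is odd and $K$ is real, $u$ is not a $p$-th power in $K(\mu_{p^k})$. So there is a large split prime $\ell\equiv1\pmod{p^k}$ such that $u$ is not a $p$-th power modulo the primes above $\ell$. There is then a homomorphism
$$t_\ell:(\mathcal O_K/\ell)^\times/\mathbb F_\ell^\times\to\mathcal O/p^k,\qquad t_\ell(u)=2\log_pu.$$
Lift it to an $\mathcal O$-valued function and extend it by zero. Let the superscript $[\ell]$ denote the removal of exponents divisible by $\ell$.

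By \eqref{cobound}, $C_{z,uz}(f)\equiv M_z(f(u\,\cdot)-f)$ for any Schwartz function $f$. Apply this to $f=\varphi_it_\ell$, and use the denominator bound of Lemma \ref{mock}. We find that
$$N_0\Big(C_{z,uz}(\varphi_it_\ell)-2\log_p(u)M_z(\varphi_i)^{[\ell]}\Big)$$
is congruent modulo $p^k$ to a weakly holomorphic form. Here $N_0$ is a non-zero integer, which we enlarge when needed. Both $N_0$ and the prime-to-$\ell$ part of the level are independent of $k$.

The homomorphism $N_0\big(\log_p(\lambda/\bar\lambda)-t_\ell(\lambda)\big)$ kills units and rational numbers. If the class number divides $N_0$, it extends to an anti-invariant homomorphism $t_k$ from the ideals prime to $\ell$ to $\mathcal O/p^k$. This is a character of $G_K$ unramified outside $p\ell$. Its component at $p$ is $-N_0\log_p(x/\bar x)$.

Let $G$ be the series obtained from $\theta^{[\ell]}$ by replacing $\xi(\mathfrak a)$ with $\xi(\mathfrak a)t_k(\mathfrak a)$. It differs from $N_0\sum_iC_{z,uz}\big(\varphi_i\cdot(\log_p(\lambda/\bar\lambda)-t_\ell)\big)^{[\ell]}$ by a combination of the classical forms $\theta(\varphi_i)^{[\ell]}$. Therefore
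$$Y_k=N_0Y^{[\ell]}-G$$
is a $p$-adic modular form modulo $p^k$. It is ordinary, because $(U_p-\alpha)^2$ kills it.

\emph{Step 2: passage to the limit.} The coefficients of $\theta^{[\ell]}+XY_k$ are multiplicative. By Chebotarev's theorem, the functional $t\mapsto a_1(t(\theta^{[\ell]}+XY_k))$ is then multiplicative on products of the $T(g)$ and a power of $U_r$. So it carries $T$ to a pseudo-character $\tr\rho+Xd_k$ satisfying \eqref{atp}. By \eqref{atr}, it also satisfies \eqref{rec} at each $r\neq p,\ell$, for $j$ beyond a bound independent of $k$.

The series $\theta^{[\ell]}+XG$ likewise satisfies \eqref{rec}, for the trace $\tr\rho+Xe_k$ of $\mathrm{Ind}\,\xi(1+Xt_k)$. The pseudo-character identities and \eqref{rec} are linear in the coefficient of $X$. So they hold for $\tr\rho+X(d_k+e_k)$ and the series $N_0Y^{[\ell]}$.

Now $(d_k+e_k)(\mathrm{Frob}_r)=N_0b_r$ for almost all $r$. Hence the $d_k+e_k$ are compatible as $k$ varies, and their limit divided by $N_0$ is a continuous deformation of $\tr\rho$. Its determinant is constant on an open subgroup of inertia at $p$, since the weight is one and the level at $p$ is bounded. So the determinant is constant. We obtain a cocycle $c^-$ with $c_{11}^-=0$ for which \eqref{rec} holds.

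\emph{Step 3: the condition at $p$.} The function $d_k$ comes from the cocycle $N_0c^--\mathrm{diag}(t_k,-t_k)$ modulo $p^k$. The eigenvalue of $U_p$ on $\theta^{[\ell]}+XY_k$ is $\alpha(1+XN_0\omega^-(p))$. By Lemma \ref{galois}(ii),
$$N_0\log_p(x/\bar x)+N_0c_{21}^-(x)\equiv N_0\,\omega^-(\Nm x)$$
modulo $p^{k-O(1)}$. Letting $k\to\infty$ gives the formula.

The same argument applies to each twist of $\xi$. For an odd twist we use the conjugate character, which has the required signature. The resulting traces are the twists of $\tr(c^-\rho)$, because they agree with them at almost all Frobenius elements.
\end{proof}

\subsection{The end of the proof}
It remains to control $W'_x$ without losing equivariance at the primes of $S$.

\begin{lemma}\label{splitting}
Let $\X$ be as in \eqref{ext}, and suppose \eqref{rec} holds for all twists at the primes of $S$. Let $\LL\subset R$ be a $\Qb$-subspace containing $\tr(c\rho)(g)$ for all Frobenius lifts $g$ at those primes. Then $\X$ has an $\SL_2(\Z_S)$-equivariant section on which $W'_x$ takes values in $\LL$.
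\end{lemma}
\begin{proof}
We first show that $\bar\X=\X/(\pi_S\otimes\LL)$ splits under $\GL_2(\Q_r)$, for each $r\in S$. If $\pi_r$ is supercuspidal, this holds because $\bar\X$ has a central character. Otherwise $\pi_r$ is an irreducible principal series with characters $\chi_1,\chi_2$, and after twisting $\chi_1$ is unramified. There are two cases.

If $\chi_2$ is ramified, apply \eqref{rec} to a lift $g$ with $\chi_1(g)\ne\chi_2(g)$. It shows that $U_r$ acts on the newvectors of $\bar\X$ by the scalar $\chi_1(r)$. So the torus acts by a character on the corresponding part of the Jacquet module.

If $\chi_2$ is unramified, compare \eqref{rec} with the Hecke recursion. It shows that $T_r$ acts on the spherical vectors of $\bar\X$ by a scalar. So the Jacquet module of $\bar\X$ is a module over $\Qb[U]/\big((U-\chi_1(r))(U-\chi_2(r))\big)$, and over this ring the Jacquet module of $\pi_r$ is free.

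In either case the $\chi_1$-functional on the Jacquet module of the submodule extends to $\bar\X$. Frobenius reciprocity turns the extended functional into a retraction.

So $\bar\X$ is $\pi_r$-isotypic for every $r\in S$, and it has a $G_S$-equivariant section. On that section $W'_x$ is a constant multiple of $W_S$ modulo $\LL$, by the uniqueness of Whittaker functionals. Subtract this multiple, and lift the section to $\X$ equivariantly for the compact group $\SL_2(\Z_S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wt1}]
Form the Baer combination $\X=\X^+-\frac12\X^-$. By Proposition \ref{key}, its character $c_{21}$ equals $\log_p$ on the units of $K_p$. Hence $c_{21}=\kappa$, and
\begin{equation}\label{kp}
\kappa_p(\lambda)=\omega(\Nm\lambda)+\tfrac12\log_p(\lambda/\bar\lambda).
\end{equation}
By Lemma \ref{galois}(i), we may apply Lemma \ref{splitting} with $\LL$ the sum of the $\LL_r$ over the non-split $r\in S$. Write $W_S\mapsto W_S'$ for the resulting map.

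Let $\epsilon$ be the quadratic character of $K$. Multiplication by $\epsilon_S$ identifies $\pi_S\otimes\epsilon$ with $\pi_S$, and it commutes with $\SL_2(\Q_S)$. Since $(1+\epsilon)\tr(c\rho)=0$, Lemma \ref{splitting} applies with $\LL=0$ to the Baer sum of $\X$ and $\X\otimes\epsilon$. So $W_S\mapsto W_S'+\epsilon_S(\epsilon_SW_S)'$ is an equivariant map from $\pi_S$ to $\pi_S\otimes R$, and it takes values in $\pi_S\otimes\LL$. After subtracting half of it from our section, we have $(\epsilon_SW_S)'=-\epsilon_SW_S'$.

Take the $W_S$ attached to $\varphi$, and let $Y(\varphi)$ be the identity component of its lift. Two equivariant lifts differ by an equivariant family of classical forms. So the constructions of $\X^\pm$, together with \eqref{unfold}, show that
$$Y(\varphi)+\tfrac12\log_pZ(\varphi^\psi)-\EE\,\theta(\varphi^\psi)$$
is an equivariant family of overconvergent forms. By \eqref{shape}, the $n$-th coefficient of $Y(\varphi)$ is $\omega(n)a_{\varphi^\psi}(n)+A_n(\varphi)$, where
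\begin{equation}\label{An}
A_n(\varphi)=W'_S(n)W^S(n)+W_S(n)\sum_{r\notin S\cup\{p\}}\dot W_r(n)\prod_{r'\notin S\cup\{r\}}W_{r'}(n).
\end{equation}
By \eqref{kp}, $Y(\varphi)+\frac12\log_pZ(\varphi^\psi)=F(\varphi)+\omega(\delta)\theta(\varphi^\psi)$. This proves the main assertion.

By Lemma \ref{galois}(i) and the Hecke recursion, $\dot W_r(n)$ vanishes unless $r$ is inert and $\ord_rn$ is odd and positive. In that case it is a non-zero element of $\LL_r$. This proves (c).

The function $W_S$ is supported on $\delta\Nm K_S^\times$, so $W'_S$ is supported where $\epsilon_S(n/\delta)=-1$. Thus every non-zero term of \eqref{An} has $\prod_{r\ne p}\epsilon_r(n/\delta)=-1$, and the product formula gives (a).

Finally, passing from $\varphi$ to $\varphi'$ replaces $W_S(y)$ by $\alpha^{-2}W_S(y/p^2)$. It does the same to $W_S'$, by equivariance under $\mathrm{diag}(p,p^{-1})$. Since $W_p(p^2n)=\alpha^2W_p(n)$ for $n\in\Z_p$, we get (b).
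\end{proof}

\section{Algebraicity of RM values}\label{main}

For $t\in\A_{K,f}^\times$, let $m(t)$ be the matrix acting on the column vector $(\tau,1)$ by $t$. The isometry $t\cdot Q=(Q\circ m(t))/\Nm t$ multiplies $\lambda$ by $t/\bar t$ and fixes $x$. Write $m(t)\in g\GL_2(\hat\Z)$ with $g\in\GL_2^+(\Q)$. Then
$$\phi(t\cdot Q)=s(t)\,\phi\big((Q\circ g)/\det g\big),$$
where $s(t)$ is the sign by which the Artin symbol $\sigma_t$ acts on $\sqrt{-d}$. So replacing $\phi$ by $\phi(t\,\cdot)$ in \eqref{Rtau} gives $R_D[\tau_t]^{s(t)}$. Here $\tau_t=g^{-1}\tau$ is the RM point of the lattice $t^{-1}(\Z\tau+\Z)$.

If $p$ is ramified, a uniformiser of $K_p$ interchanges the two vertices nearest to $\tau$. In all cases, therefore, $t\mapsto J_D[\tau_t]^{s(t)}$ is an odd function on $\Gal(H/K)$, up to $\doteq$. For an odd character $\psi$, let $J_{D,\psi}\in\Qb\otimes K_p^\times$ be the average of $\psi(t)s(t)\otimes J_D[\tau_t]$. Define $R_{D,\psi}$ in the same way from \eqref{Rtau}, averaging also over the nearest vertices.

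\begin{proof}[Proof of Theorems A and B]
Fix an odd character $\psi$, and write $U=U_{p^2}$.

\emph{Step 1: an overconvergent form of weight $3/2$.} For $j=0,1$ put
$$L_j=\{\lambda\in K_p:\delta\Nm\lambda\in p^j\Z_p\}\oplus\Z_pQ_\tau.$$
If $p$ is inert, then $L_0=V(\Z_p)$. Suppose $p$ is ramified, and diagonalise $Q_\tau$ over $\Z_p$ with $p\mid a_\tau$. The lattices of the two nearest vertices are then $\Lambda=\{[a,b,c]\}$ and $\Lambda'=\{[pa,b,c/p]\}$, with $a,b,c\in\Z_p$. We find $\Lambda\cap\Lambda'=L_0$ and $\Lambda+\Lambda'=p^{-1}L_1$. A form in $\Lambda+\Lambda'$ with integral discriminant lies in $\Lambda$ or in $\Lambda'$. Hence
$$1_\Lambda+1_{\Lambda'}=1_{L_0}+1_{p^{-1}L_1}\cdot1_{\nu\in\Z_p}.$$

Use \eqref{split} to write $\phi^p\otimes1_{L_0}=\sum_h\varphi_h\otimes e_h$, with $\varphi_h$ as in Theorem \ref{wt1}. Let $\vartheta(e_h)$ be the unary theta series of $e_h$, and put $\Omega_0=\sum_hF(\varphi_h)\vartheta(e_h)$. Define $\Omega_1$ in the same way, keeping only the exponents of $F(\varphi_h)$ that lie in $p\Z_p$. Substitute $q\mapsto q^4$, and set
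$$\Omega=\Omega_0\quad(p\text{ inert}),\qquad \Omega=\tfrac12(\Omega_0+\eta U\Omega_1)\quad(p\text{ ramified}).$$

The function $\EE(q)-\EE(q^p)$ is overconvergent. So by Theorem \ref{wt1}, $\Omega$ is the sum of an overconvergent form and of $\EE$ times a combination of the series $C_{z,uz}(\phi(t\,\cdot))$. These series vanish by \eqref{degzero}. By equivariance, $\Omega$ is thus an overconvergent form of weight $3/2$, of tame level $4$ and trivial character, satisfying the plus condition.

By Lemma \ref{cusp}, we may replace the terms $M_z$ by the series $N_z$ at the cost of a classical weakly holomorphic form. The constant $\kappa_p(p)$ introduced by $U$ also contributes only a classical form. Subtract these forms and rescale by a non-zero rational number. By \eqref{Rtau}, we obtain an overconvergent form, still called $\Omega$, with
\begin{equation}\label{coeff}
a_0(\Omega)\in\Qb\log_p\varepsilon,\qquad a_D(\Omega)=\kappa_p(R_{D,\psi})+\mathsf A_D\quad(dD\text{ not a square}).
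\end{equation}
Here $\sum\mathsf A_Dq^D$ is the contribution of the series $A(\varphi_h)$.

\emph{Step 2: the algebraic terms.} The contribution of the $A(\varphi_h)$ to $a_D(\Omega_0)$ is
\begin{equation}\label{AD}
\sum_{x\in\Z}A_n(\varphi_x),\qquad n=\frac{dDD_\tau-x^2}{4dD_\tau},
\end{equation}
where $\varphi_x$ is the restriction of $\phi^p\otimes1_{L_0}$ to the plane with last coordinate $x$.

Since $V$ is isotropic, $-x^2/(4dD_\tau\delta)$ is a norm from $K_p$. By Theorem \ref{wt1}(a), $n/\delta$ is not. So there is no $p$-adic cancellation in the sum $D/4=n+x^2/(4dD_\tau)$. In particular the terms for $Dp^2$ are exactly the pairs $(p^2n,px)$, where $(n,x)$ is a term for $D$.

Theorem \ref{wt1}(b) and $\chi(pQ)=\eta\chi(Q)$ now show that \eqref{AD} is multiplied by $\eta$ when $D$ is replaced by $Dp^2$. They also show that $\eta U\Omega_1$ makes the same contribution as $\Omega_0$. Hence $\mathsf A_D$ is a fixed multiple of \eqref{AD}, and $\mathsf A_{Dp^2}=\eta\mathsf A_D$.

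In each non-zero term $p$ divides $dDD_\tau-x^2$. So by Theorem \ref{wt1}(c), $\mathsf A_D$ lies in the sum of the $\LL_r$ over the primes allowed in Theorem B(3).

\emph{Step 3: classicality.} By Lemma \ref{conv} and Step 2, for admissible $D$ we have
$$\lim_{k\to\infty}a_D\big((\eta U)^k(1+\eta U)\Omega\big)\equiv\kappa_p(J_{D,\psi})+2\mathsf A_D\pmod{\Qb\log_p\varepsilon}.$$
The slope zero part of the sequence on the left is recurrent and converges, so it is constant. Let $\Phi$ be the projection of $(1+\eta U)\Omega$ to the generalised $\eta$-eigenspace of $U$. Then $a_D(\Phi)$ equals the limit, and $(U-\eta)^i\Phi$ has vanishing coefficients at all admissible $D$ for $i\geq1$.

We use two known facts. First, an overconvergent $U$-eigenform of weight $\kappa'+\frac12$ and slope less than $2\kappa'-1$ is classical \cite[\S6]{Ra}. We need the case $\kappa'=1$, with slope zero. Second, the plus space of weight $3/2$ and level $4p$ is spanned by newforms and one rational Eisenstein series with $U=1$ and non-zero constant term. A form in this space with $U=\eta$ has $a_D=0$ whenever $\big(\frac{-D}p\big)=\eta$ (\cite{Ko}, \cite[\S12]{Gr}). Such a form is therefore determined by its admissible coefficients.

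If $(U-\eta)\Phi$ were non-zero, the last non-zero form $(U-\eta)^i\Phi$ would contradict these facts. So $\Phi$ is a classical eigenform. By \eqref{coeff}, its Eisenstein part has coefficients in $\Qb\log_p\varepsilon$. Thus there is a cusp form $\Phi_\psi\in S^\eta$, with coefficients in $R$, such that
\begin{equation}\label{final}
\kappa_p(J_{D,\psi})+2\mathsf A_D\equiv a_D(\Phi_\psi)\pmod{\Qb\log_p\varepsilon}.
\end{equation}

\emph{Step 4: algebraic numbers.} Let $\beta$ lie in the $\psi^{-1}$-eigenspace of $\Qb\otimes H^\times$. Since $\kappa(\beta)=0$,
$$[H:K]\,\kappa_p(\beta)=-\kappa(\text{the prime-to-$p$ part of the divisor of }\beta).$$
Every divisor in this eigenspace is the divisor of such a $\beta$. We can therefore choose $\alpha_{D,\psi}$ in the eigenspace with
$$\kappa_p(\alpha_{D,\psi})=-2\mathsf A_D,\qquad\ord_p\alpha_{D,\psi}=\ord_pJ_{D,\psi}.$$
Away from $p$ it is supported on the primes found in Step 2. As $\kappa_p=\log_p$ on units, \eqref{final} becomes
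$$\log_pJ_{D,\psi}\equiv\log_p\alpha_{D,\psi}+a_D(\Phi_\psi)\pmod{\Qb\log_p\varepsilon}.$$

Multiply by $\psi(t)^{-1}$, sum over the odd $\psi$, and apply a $\Q$-linear retraction $\Qb\to\Q$ to the first tensor factor. We obtain elements $\alpha_D\in H^\times\otimes\Q$ and cusp forms $\Phi_t$ such that $J_D[\tau_t]^{s(t)}$ and $\sigma_t\alpha_D$ have the same valuation, and
$$s(t)\log_pJ_D[\tau_t]\equiv\log_p(\sigma_t\alpha_D)+a_D(\Phi_t)\pmod{\Q\log_p\varepsilon}.$$
Taking $t=1$ and absorbing the powers of $\varepsilon$ into $\alpha_D$ proves Theorem A.

A relation $c$ kills every $\Phi_t$, and a unit of $K_p$ with logarithm zero is a root of unity. Hence
$$\Psi_c[\tau_t]^{s(t)}\doteq\sigma_t\prod_D\alpha_D^{c(D)}.$$
This is Theorem B for $\Psi_c$. Lemma \ref{compare}, applied to suitable powers, extends it to the other cocycles.
\end{proof}

\subsection{Generation of ring class fields}
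Assume now that $p$ is inert.

\begin{lemma}\label{many}
For each odd $\psi$, there are infinitely many primes $r$ such that $\mathsf A_D$ has a non-zero component in $\LL_r$ for some admissible $D$.
\end{lemma}
\begin{proof}
Let $W_{x,S}$ be the Kirillov function at $S$ attached to $\varphi_x$. It is periodic in $x$, with period prime to $p$. It is even in $x$, because $\phi(-Q)=-\phi(Q)$ and $\xi_S(-1)=-1$.

We first check that some $W_{x,S}$ is non-zero. Move $\tau$ by $\SL_2(\Z)$ so that $a_\tau$ is prime to $S$, and take $Q=[0,0,1]$, for which $\lambda=1$. If $t=e\tau+f\in K_S^\times$, then $t\cdot Q=[e^2,2ef,f^2]/\Nm t$. This is integral only if $t$ is a scalar times a unit of the order $\Z_S\tau+\Z_S$. For such $t$ we have $\phi(t\cdot Q)=s(t)=\psi(t)$. So for $x=-2a_\tau$ the integral $W_{x,S}(\delta)$ is a non-zero multiple of a volume.

Let $m_S>0$ be the $S$-part of $\delta$. Let $r$ run over the large primes for which $rpm_S$ is sufficiently close to $\delta$ in $\Q_S^\times$. They form an arithmetic progression, and by the product formula they are inert. For $m\in\frac1{4dD_\tau}\Z_{>0}$ put
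$$b_m(x)=W_{x,S}(rm)\,W^S(m).$$
This does not depend on $r$, and $b_{pm_S}\ne0$. Let $m_0$ be least with $b_{m_0}\ne0$, and choose $x_0$ prime to $p$ with $b_{m_0}(x_0)\ne0$.

Define $D$ by $D/4=rm_0+x_0^2/(4dD_\tau)$. For large $r$, formulas \eqref{An} and \eqref{AD} show that only $n=rm_0$ and $x=\pm x_0$ contribute to the $\LL_r$-component of $\mathsf A_D$. That component is therefore a non-zero multiple of $2b_{m_0}(x_0)\dot W_r(r)\ne0$. In particular $D$ is an integer congruent to $0$ or $3$ modulo $4$. By Theorem \ref{wt1}(a) we have $p\mid m_0$, so $dDD_\tau\equiv x_0^2\pmod p$ and $D$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem C]
Fix an odd $\psi$. If $\sum c(D)\mathsf A_D$ vanished for every relation $c$, the $\mathsf A_D$ would span a $\Qb$-space of dimension at most $\dim S^\eta$. This contradicts Lemma \ref{many}. So the relations for which the $\psi^{-1}$-component of $\Psi_c[\tau]\in H^\times\otimes\Q$ is trivial lie in a proper subspace.

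Choose $c$ outside these finitely many subspaces. An element of $\Gal(H/K)$ that fixes a power of $\Psi_c[\tau]$ is then killed by every odd character. The odd characters generate the dual group, so that element is trivial.
\end{proof}

\end{document}
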